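# On resonances and the weak Huygens principle for convex polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Outside a smooth nontrapping obstacle, or a nontrapping polygon in the plane, the local part of a wave becomes smoother as time passes, and a logarithmic neighbourhood of the real axis is free of resonances at high frequency. For polyhedra in three or more dimensions both statements have remained open, even for a cube. We prove them for every convex polyhedron in $\mathbb R^n$, with a Dirichlet or a Neumann condition on each facet. In particular, the eventual compactness conjectured by Lax and Phillips holds for these obstacles. Following the half-space matching method, we cover the exterior by overlapping half-spaces and impose a radiation condition in each. The main step is to show that a wave satisfying these conditions carries its energy along straight lines, even when it glides along faces and edges, up to an error bounded by a power of the wavelength.

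## 1. Introduction and the scattering problem

### 1.1. Resonance-free regions and diffraction

Suppose that all rays leave a neighbourhood of an obstacle within a bounded time. Lax and Phillips [11] conjectured that the operator taking localised Cauchy data to the local part of the wave at time $t$ is then compact for large $t$. For smooth obstacles this operator is in fact eventually smoothing [12, 13]. This property, the weak Huygens principle, implies that the resolvent continues analytically into a logarithmic region below the real axis [19].

If the obstacle has corners, a diffracted ray can travel from corner to corner for ever. Baskin and Wunsch [1] showed that this trapping is harmless for nontrapping polygons with no three collinear vertices, and for a class of manifolds with isolated cone points. They obtain a logarithmic resonance-free region, and any prescribed number of derivatives is gained after a long enough time. The width of the region is studied further in [9, 10].

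To our knowledge no such result is available for a polyhedron in dimension $n\ge3$. For star-shaped Dirichlet obstacles, Morawetz's identities [16, 5] give a resolvent bound on the real axis, and hence a resonance-free strip of fixed width, but no gain of regularity. The propagation theorem for manifolds with corners [20] allows a ray to turn at an edge or a vertex with undiminished strength. Melrose, Vasy and Wunsch [14] show that diffracted waves are weaker under a nonfocusing hypothesis, but their argument requires regularity along incoming glancing rays. Outside a convex polyhedron, every trapped ray is glancing.

### 1.2. Our main results

Let $H$ be the Laplacian outside a convex polyhedron, $R(k)=(H-k^2)^{-1}$, and $\chi\in C_c^\infty(\mathbb R^n)$. Our main results are Theorems 4.1 and 4.3. The first states that, for some $\delta>0$, there are no resonances in a region
$$\operatorname{Re}k\ge k_0,\qquad \operatorname{Im}k\ge-\delta\log\operatorname{Re}k, \tag{1.1}$$
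and that in this region
$$\|\chi R(k)\chi\|_{L^2\to L^2}\le C|k|^{-1}e^{M\max(0,-\operatorname{Im}k)}. \tag{1.2}$$
The second states that $\chi H^{N/2}e^{-it\sqrt H}\chi$ is bounded on $L^2$ once $|t|\ge T(N+1)$.

The starting point comes from the half-space matching method [3], and especially from its analysis for real wavenumbers by Bonnet-Ben Dhia, Chandler-Wilde and Fliss [2]. There the exterior of a convex polygon is covered by overlapping half-planes, the solution is represented in each by its trace, and the radiation condition is imposed half-plane by half-plane. We do not need their integral equations. We use a high-frequency form of their viewpoint: a wave is *outgoing* if it has almost no downward component in any half-space that misses the obstacle. Compare also the upward propagating radiation condition of [6].

This condition survives three operations: passing to a tangent cone, taking a Fourier transform along an edge, and magnifying at a vertex. The last is the delicate one, and follows from the half-space representation (§3.2). Together they permit an induction on the dimension.

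### 1.3. The significance of our results

Theorems 4.1 and 4.3 extend the conclusions of [1] to obstacles with edges and vertices, in every dimension. The region (1.1) and the smoothing are new for Dirichlet as well as Neumann conditions. The propagation result behind them, Theorem 2.3, needs no parametrix at a vertex and no restriction on glancing rays.

Several other ingredients are borrowed. Arguing by contradiction with phase-space measures is as in [4], although we keep the measures at positive wavelength in order to retain a power gain. Separation of variables on cones is as in [7]. That a thin incident wave hardly excites low angular modes is a form of the nonfocusing principle of [15]. The passage from a crude bound to (1.2) is a version of the maximum principle of [18].

### 1.4. The scattering problem and the structure of the paper

Let $K\subset\mathbb R^n$, $n\ge2$, be a compact convex polyhedron with nonempty interior, and let $\Omega:=\mathbb R^n\setminus K$. Each facet of $K$ is declared sound-soft or sound-hard. Then $H$ is the self-adjoint operator of the form $\int_\Omega|\nabla u|^2$, defined on the functions in $H^1(\Omega)$ that vanish on the sound-soft facets. It is a black box Hamiltonian, so $R(k):L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\operatorname{Im}k>0$ to $\operatorname{Re}k>0$ ([17], [8, Chapter 4]). Its poles are the resonances.

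In §2 we formulate the radiation condition, state the propagation theorem, and reduce it to the case of a vertex. That case is treated in §3. The main theorems are proved in §4, and §5 lists some remaining questions.

## 2. The half-space formulation

### 2.1. Tame and negligible quantities

Let $h$ run through a sequence tending to $0$. All other quantities may depend on $h$. We call $X$

- *tame* if $X=O(h^{-\delta})$ for every $\delta>0$;
- *negligible* if $X=O(h^\delta)$ for some $\delta>0$;
- *moderate* if $X>0$ and both $X$ and $1/X$ are tame.

These notions do not change if $h$ is replaced by a parameter lying between two fixed positive powers of $h$. We write $X\approx Y$ if $X-Y$ is negligible, and $X\approx Y+O(Z)$ if $|X-Y|$ is at most $CZ$ plus a negligible quantity. Constants $C$ are independent of $h$ and of all auxiliary parameters.

If $X$ is not negligible, then $1/X$ is tame along a subsequence. This gives the first of the following principles. The second follows by choosing the largest term.

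**(P1)** Let $\Lambda$ be tame and $c>0$. If $X\approx O(\Lambda L^{-c})$ for every sufficiently large tame $L$, then $X\approx0$.

**(P2)** A sum with a tame number of terms is negligible if every selection of one term for each $h$ is negligible.

A *tame symbol* is a real $a\in C_c^\infty(\mathbb R^{2m})$, supported in a ball of tame radius, each of whose derivatives has tame supremum. Then $h^\delta a$ is bounded in the class $S(1)$ for every $\delta>0$. So the semiclassical calculus [21, Chapter 4] applies to its Weyl quantisation $\operatorname{Op}(a)$ with negligible remainders. Products of operators whose supports are a moderate distance apart are $O(h^\infty)$.

We also use the isometry $\mathcal T:L^2(\mathbb R^m)\to L^2(\mathbb R^{2m})$ given by
$$\mathcal Tu(x,\xi):=2^{-m/2}(\pi h)^{-3m/4}\int e^{-i\xi\cdot(y-x)/h-|y-x|^2/2h}u(y)\,dy .$$
If $u,v$ have tame norms, then $\int a\,\mathcal Tu\,\overline{\mathcal Tv}\approx\langle\operatorname{Op}(a)u,v\rangle$, and $\mathcal T(\vartheta u)\approx\vartheta\,\mathcal Tu$ in $L^2$ whenever $\vartheta(x)$ has tame gradient.

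Throughout, $B_r$ is the ball of radius $r$ about $0$, and $\varphi$ is a fixed smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

### 2.2. Outgoing families

In §§2–3, $K\subsetneq\mathbb R^m$, $m\ge1$, is either a compact convex polyhedron or a closed convex polyhedral cone with apex $0$. It has nonempty interior, and $\Omega$ and $H$ are defined as in §1.4. Functions on $\Omega$ are extended by zero.

For a unit vector $\omega$ put $\sigma(\omega):=\sup_{x\in K}x\cdot\omega$. The overlapping half-spaces $\{x\cdot\omega>\sigma(\omega)\}$ cover $\Omega$. The Lipschitz function
$$\beta(x,\xi):=\sup_{|\omega|=1}\max\bigl\{0,\min\{1,\ x\cdot\omega-\sigma(\omega),\ -\xi\cdot\omega\}\bigr\}$$
is positive exactly when $x$ lies in one of these half-spaces and $\xi$ points towards its boundary.

**Definition 2.1.** Let $E\in\mathbb R$ be tame. A family $u\in D(H)$, with source $g$ defined by
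$$(h^2H-E)u=hg, \tag{2.1}$$
is *admissible* if it is supported in a ball of tame radius and $\|u\|,\|g\|$ are tame. We set $d\mu:=|\mathcal Tu|^2dx\,d\xi$ and $d\nu:=\mathcal Tu\,\overline{\mathcal Tg}\,dx\,d\xi$. The family is *outgoing* if, in addition, $\mathcal E(u):=\int\beta\,d\mu\approx0$.

Testing (2.1) with $\vartheta^2u$, for real Lipschitz $\vartheta$, gives
$$\|h\nabla(\vartheta u)\|^2=E\|\vartheta u\|^2+\|hu\nabla\vartheta\|^2+h\operatorname{Re}\langle g,\vartheta^2u\rangle . \tag{2.2}$$
In particular $\|h\nabla u\|$ is tame. Here and below, gradients are taken in $\Omega$.

**Lemma 2.2.** *Let $u$ be admissible.*

*(i) For moderate $\lambda$,*
$$\mu\{|\xi|\ge\lambda\}\approx O\bigl(\lambda^{-2}\|h\nabla u\|^2+\lambda^{-1}\|u\|\,\|h\nabla u\|\bigr).$$
*The same bound holds for the mass of the semiclassical Fourier transform of $u$.*

*(ii) $u$ is outgoing if and only if $\|\operatorname{Op}(b)u\|\approx0$ for every tame symbol $b$ supported in a set*
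$$\{x\cdot\omega\ge\sigma(\omega)+1/L,\ \ \xi\cdot\omega\le-1/L\}, \tag{2.3}$$
*where $L\ge1$ is tame and $\omega$ may depend on $h$.*

*(iii) Let $\vartheta$ be real and smooth, with tame derivatives of all orders $\ge0$ and zero normal derivative on $\partial\Omega$. Then $\vartheta u$ is admissible, with source $\vartheta g-2h\nabla\vartheta\cdot\nabla u-hu\Delta\vartheta$. It is outgoing if $u$ is.*

*Proof.* (i) Since $\Omega$ is uniformly Lipschitz, the trace inequality gives
$$\int_{\operatorname{dist}(x,K)<t}|u|^2\le Ct\|u\|\,\|u\|_{H^1(\Omega)},\qquad 0<t\le1. \tag{2.4}$$
A segment $[x,x+z]$ either misses $K$ or has both ends within $|z|$ of $K$. Hence
$$\|u(\cdot+z)-u\|^2\le|z|^2\|\nabla u\|^2+C|z|\,\|u\|\,\|u\|_{H^1(\Omega)}.$$
Averaging over $|z|\le h/\lambda$ gives the bound for the Fourier transform. The $\xi$-marginal of $\mu$ is the Fourier density convolved with a Gaussian of width $h^{1/2}$.

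(ii) Necessity follows from $\|\operatorname{Op}(b)u\|^2\approx\int b^2d\mu$. For sufficiency, cover the part of $\{\beta\ge2/L,\ |\xi|\le L\}$ lying over a neighbourhood of $\operatorname{supp}u$ by a tame number of balls of radius $1/(4L)$. The double of each ball lies in a set (2.3), so by (P2) the union has negligible measure. The remaining contribution to $\mathcal E(u)$ is controlled by (i) and (P1).

(iii) This follows by integration by parts and from $\mathcal T(\vartheta u)\approx\vartheta\,\mathcal Tu$. ∎

For a tame symbol $a$ define
$$\mathcal C(a):=\int(|\xi|^2-E)\,a\,d\mu,\qquad \mathcal D(a):=\int\xi\cdot\nabla_xa\,d\mu+\operatorname{Im}\int a\,d\nu .$$
We add a subscript when the family needs to be specified.

Suppose that $a$ is supported at a moderate distance from $\partial K$. Then $\mathcal C(a)\approx0$ by (2.1). Also $\mathcal D(a)\approx0$, by (2.1) and the identity $\frac ih[-h^2\Delta,\operatorname{Op}(a)]=2\operatorname{Op}(\xi\cdot\nabla_xa)$. These relations express free propagation along straight lines. For outgoing families they hold up to the boundary.

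**Theorem 2.3.** *If $u$ is outgoing, then $\mathcal C(a)\approx0$ and $\mathcal D(a)\approx0$ for every tame symbol $a$.*

Wherever the assertion about $\mathcal C$ is known, $\mu$ is concentrated on $|\xi|^2=E$. By this we mean that $\{||\xi|^2-E|\ge1/L\}$ has negligible measure for every tame $L$. To see it, take $a$ equal to $|\xi|^2-E$ times a cutoff, and use Lemma 2.2(i) and (P1).

### 2.3. Reduction to a vertex

We prove Theorem 2.3 by induction on $m$. In each dimension we treat first cones containing a line, then pointed cones (those containing no line), and finally compact polyhedra. When $m=1$ the first class is empty.

**Lemma 2.4.** *(i) If Theorem 2.3 holds for all cones in $\mathbb R^m$, it holds for compact $K\subset\mathbb R^m$.*

*(ii) If it holds for all cones in $\mathbb R^m$ that contain a line, then for a pointed cone it holds for symbols supported in $|x|\ge\rho$, for any moderate $\rho$.*

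*Proof.* Near $x_0\in\partial K$, the set $K$ coincides with its tangent cone $x_0+K_0$. Multiply $u$ by a cutoff that is radial about $x_0$ and supported in this neighbourhood. The result is admissible for $x_0+K_0$. It is also outgoing, because $K\subset x_0+K_0$, so that passing to the cone decreases $\beta$. For symbols supported well inside the set where the cutoff is $1$, the functionals $\mathcal C$ and $\mathcal D$ change negligibly. A finite partition of unity applied to $a$ proves (i).

For (ii), cover $\partial K\cap\{1\le|x|\le2\}$ by finitely many such neighbourhoods and use their dyadic dilates. Only a tame number of pieces occur, and each $K_0$ contains the line $\mathbb Rx_0$. Now apply (P2). ∎

**Lemma 2.5.** *If Theorem 2.3 holds for a cone $K'\subset\mathbb R^{m-1}$, it holds for $K'\times\mathbb R$.*

*Proof.* Write $x=(x',z)$ and $\xi=(\xi',\zeta)$. We treat $\mathcal D$; the argument for $\mathcal C$ is the same but simpler.

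Expand $a$ in a real Fourier series in $z$ on an interval of tame length, and multiply each term by the square of a cutoff in $z$. Write each sine or cosine $e$ as $(2+e)-2$. By (P1) and (P2), it then suffices to consider $a=c(x',\xi)\vartheta(z)^2$ with $c$ and $\vartheta$ tame.

Put $v:=\vartheta u$, with source $G=\vartheta g-2h\vartheta'\partial_zu-h\vartheta''u$. The derivative $\partial_z$ commutes with extension by zero. So the middle term of $G$ contributes $\int\zeta\,c\,(\vartheta^2)'\,d\mu$ to $\operatorname{Im}\langle\operatorname{Op}(c)v,G\rangle$, up to a negligible error. Hence $\mathcal D_u(a)\approx\mathcal D_v(c)$.

Let $v_\zeta$ and $G_\zeta$ be the unitary semiclassical Fourier transforms in $z$. For almost every $\zeta$ they satisfy (2.1) outside $K'$, with energy $E-\zeta^2$. Since $\beta$ does not depend on $(z,\zeta)$,
$$\mathcal D_v(c)\approx\int d_\zeta\,d\zeta,\qquad \mathcal E(v)=\int\mathcal E(v_\zeta)\,d\zeta,\qquad\text{where } d_\zeta:=\mathcal D_{v_\zeta}(c(\cdot,\cdot,\zeta)).$$
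Let $n_\zeta:=\|v_\zeta\|^2+\|G_\zeta\|^2$. Choose a tame $\Lambda\ge1$ with $\int n_\zeta\,d\zeta\le\Lambda$ and $|d_\zeta|\le\Lambda n_\zeta$, and a negligible $\varepsilon>0$ with $\mathcal E(v)\le\varepsilon$.

Suppose that $\eta:=\int|d_\zeta|\,d\zeta$ is not negligible, and pass to a subsequence on which $1/\eta$ is tame. For each $h$ there is a $\zeta$ with
$$|d_\zeta|>\frac\eta3\Bigl(\frac{n_\zeta}\Lambda+\frac{\mathcal E(v_\zeta)}\varepsilon\Bigr).$$
This $\zeta$ is tame, since $d_\zeta\ne0$. The family $v_\zeta/\sqrt{n_\zeta}$ is admissible and has $\mathcal E\le3\Lambda\varepsilon/\eta\approx0$, so it is outgoing. But its value of $|\mathcal D|$ exceeds $\eta/(3\Lambda)$, which contradicts the hypothesis. ∎

## 3. Propagation through a vertex

In this section $K$ is a pointed cone, and we assume the conclusion of Lemma 2.4(ii). It remains to prove the following.

**Proposition 3.1.** *Under this assumption, Theorem 2.3 holds for $K$.*

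### 3.1. Radial estimates

Write $x=r\theta$ and $\Sigma:=\Omega\cap S^{m-1}$. Let $A\ge0$ be the Laplace–Beltrami operator on the Lipschitz set $\Sigma$, with the inherited boundary conditions. It has discrete spectrum. For $m=1$, $\Sigma$ is a point and $A=0$.

We call $u\in D(H)$ *normalised* if $E=1$, $\operatorname{supp}u\subset\overline{B_1}$ and $\|u\|+\|g\|\le1$. If $|f|\le1$, then $f(A)u$ is again normalised, with source $f(A)g$.

Define $L^2(\Sigma)$-valued functions of $r$ by $Y:=r^{(m-1)/2}u$, $G:=r^{(m-1)/2}g$ and $P:=-ihY'$. Then (2.1) becomes
$$Y'=\frac ihP,\qquad P'=\frac ih(Y-WY)+iG,\qquad W:=\frac{h^2}{r^2}\Bigl(A+\frac{(m-1)(m-3)}4\Bigr). \tag{3.1}$$
Set $N:=\|Y\|^2+\|P\|^2$ and $Y_\pm:=(Y\pm P)/2$. For a real function $\gamma$ on the sphere put
$$Q^\pm_\gamma(r):=\langle\gamma Y_\pm(r),Y_\pm(r)\rangle .$$
These are the outward and inward fluxes with angular weight $\gamma$.

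**Lemma 3.2.** *Let $u$ be normalised.*

*(i) $\|u\|^2_{L^2(B_r)}\le Cr$ for $r\ge h$.*

*(ii) If $u$ has $A$-spectrum in $[\ell^2,\infty)$, with $\ell\ge2$, then $\|u\|_{L^2(B_{\ell h/4})}\le C\bigl(\ell^{-1}(\ell h)^{1/2}+h\bigr)$.*

*(iii) If $u$ has $A$-spectrum in $[0,4\ell^2]$, with $\ell\ge1$, and $\|\gamma\|_{C^1}\le1$, then for $C_0\ell h\le r\le r'$, where $C_0$ is a constant,*
$$N(r)\le C,\qquad |Q^+_1(r)-Q^-_1(r)|\le Cr^{1/2},\qquad |Q_\gamma^\pm(r)-Q_\gamma^\pm(r')|\le C\bigl(\ell h/r+r'^{1/2}\bigr).$$

*Proof.* Put $e:=N-\langle WY,Y\rangle$. From (3.1),
$$e'=\frac2r\langle WY,Y\rangle-2\operatorname{Im}\langle G,P\rangle,\qquad (re)'=N+\langle WY,Y\rangle-2r\operatorname{Im}\langle G,P\rangle. \tag{3.2}$$

(i) By orthogonality and homogeneity it suffices to treat a single eigenspace of $A$, with a constant independent of the eigenvalue.

Suppose that the eigenvalue is at least $1$. Then $W\ge0$, and $\int_0^\infty(N+\langle WY,Y\rangle)\,dr\le C$ by (2.2). Integrating the first identity in (3.2) from $r$ to $\infty$ gives $e(r)\le C$. Since $e$ is integrable, $re\to0$ along a sequence $r\to0$. The second identity then gives $\int_0^rN\le Cr$.

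Suppose that the eigenvalue is less than $1$. Then (3.1) gives $|N'|\le Chr^{-2}N+2\|G\|N^{1/2}$. Gronwall's inequality, started at $r=1$, shows that $N\le C(c)$ for $r\ge ch$, for any $c>0$. Now use (2.2) with $\vartheta=\varphi(r/ch)$. For small $c$, Poincaré's inequality along rays absorbs the term $\|\vartheta u\|^2$. This gives $\|u\|^2_{L^2(B_{ch})}\le Ch$.

(ii) Take $\vartheta=\varphi(4r/\ell h)$. The angular part of the gradient gives $\|h\nabla(\vartheta u)\|^2\ge4\|\vartheta u\|^2$. Apply (2.2) and (i).

(iii) On the given spectral subspace $\|W\|\le C(\ell h/r)^2$. So $e$ and $N$ are comparable for $r\ge C_0\ell h$, and (3.2) with Gronwall's inequality bounds $N$.

Next, $Q_1^+-Q_1^-=\operatorname{Re}\langle P,Y\rangle$ has derivative $-\operatorname{Im}\langle G,Y\rangle$ and vanishes for $r>1$. Since $\operatorname{Im}\langle g,u\rangle=0$, it equals $-\int_0^r\operatorname{Im}\langle G,Y\rangle$. This is $O(r^{1/2})$ by (i).

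For the last estimate, (3.1) gives $Y_\pm'=\pm\frac ihY_\pm\mp\frac i{2h}WY\pm\frac i2G$. Therefore
$$(Q^\pm_\gamma)'=\pm\frac1{2h}\operatorname{Im}\langle\gamma WY,Y\rangle+\frac1{2h}\operatorname{Im}\langle\gamma WY,P\rangle+O(\|G\|).$$
Multiplication by $\gamma$ preserves the form domain of $A$, so
$$|\langle\gamma Af_1,f_2\rangle-\langle\gamma f_1,Af_2\rangle|\le C\bigl(\|\nabla f_1\|\,\|f_2\|+\|f_1\|\,\|\nabla f_2\|\bigr). \tag{3.3}$$
By (3.3), the first term in $(Q_\gamma^\pm)'$ is $O(\ell h/r^2)$. Also by (3.3), $I:=\operatorname{Re}\langle\gamma WY,Y\rangle$ satisfies $I'=\frac2h\operatorname{Im}\langle\gamma WY,P\rangle+O(\ell h/r^2)$. Thus
$$(Q_\gamma^\pm-I/4)'=O(\ell h/r^2+\|G\|).$$
Integrating, and using $I=O((\ell h/r)^2)$, completes the proof. ∎

### 3.2. Properties of the half-space solution

We shall examine the vertex at scales far too small to be seen by Definition 2.1. Let $h^{1-\delta}\le\varrho\le1$ for some $\delta>0$, and let $L$ be moderate. For normalised $u$ put
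$$h':=h/\varrho,\qquad u^\varrho(x):=\varrho^{(m-1)/2}u(\varrho x),\qquad u^{\varrho,L}:=\varphi(r/4L)\,u^\varrho .$$
Then $u^\varrho$ solves (2.1) with parameter $h'$ and a source of norm at most $\varrho^{1/2}$. Its radial profile is $Y(\varrho r)$. By Lemma 3.2(i) and (2.2), $u^{\varrho,L}$ is admissible with parameter $h'$. The next lemma shows that the radiation condition is inherited as well.

**Lemma 3.3.** *Let $u$ be normalised and outgoing. Let $\ell\ge(h')^{-3/4}$, and let $f$ range over a bounded set of smooth functions supported in $[-4,4]$, with $|f|\le1$. Put $w:=f(A/\ell^2)u$. Then $w^{\varrho,L}$ is outgoing.*

*Proof.* We check Lemma 2.2(ii). Let $b$ be a tame symbol supported in $\{x\cdot\omega\ge1/L_1,\ \xi\cdot\omega\le-1/L_1\}$, where $\sigma(\omega)=0$. Use coordinates $x=(x',s)$ and $\xi=(\xi',\xi_s)$, with $s=x\cdot\omega$.

*Step 1: the downward component of $u$ is negligible on every plane $s>0$.* Choose a tame cutoff $0\le\tau(\xi')\le1$, equal to $1$ for $|\xi'|^2\le1-1/(2L_1^2)$ and supported in $|\xi'|^2\le1-1/(4L_1^2)$. Put $\lambda(\xi'):=(1-|\xi'|^2)^{1/2}$ and
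$$u_\downarrow(s):=\tau(hD')\bigl(\lambda(hD')-hD_s\bigr)u(\cdot,s),\qquad s>0 .$$
The whole half-space $s>0$ lies in $\Omega$, so $(hD_s+\lambda(hD'))u_\downarrow=-h\tau(hD')g$. This equation is the half-space representation in differential form. Its solution operator is unitary, so
$$\bigl|\,\|u_\downarrow(s)\|-\|u_\downarrow(s')\|\,\bigr|\le|s-s'|^{1/2},\qquad s,s'>0 . \tag{3.4}$$

Let $s_0\le1$ be moderate and put $u_1:=(1-\varphi(2s/s_0))u$. Then $(-h^2\Delta-1)u_1$ is negligible in $L^2(\mathbb R^m)$. Where $\xi_s\ge-\lambda/2$ or $|\xi|\ge2$, the multiplier $\tau(\lambda-\xi_s)$ is bounded by $CL_1||\xi|^2-1|$. On the rest of its support it is bounded and $\xi_s\le-1/(4L_1)$. There the Fourier transform of $u_1$ is negligible, because $u$ is outgoing. Hence $\int_{s_0}^\infty\|u_\downarrow(s)\|^2ds\approx0$.

With (3.4) this gives $\sup_{s>0}\|u_\downarrow(s)\|\approx O(s_0^{1/2})$. By (P1) the supremum is negligible.

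*Step 2: $u^{\varrho,L}$ is outgoing.* The downward component of $u^\varrho$ at height $s$ has norm $\|u_\downarrow(\varrho s)\|$. It is therefore negligible in $L^2$ on every slab of tame width in $s>0$.

By interior ellipticity we may assume that $||\xi|^2-1|\le1/(2L_1^2)$ on $\operatorname{supp}b$. There $\tau=1$ and $\lambda-\xi_s\ge1/L_1$, so $b/(\lambda-\xi_s)$ is a tame symbol. The symbol calculus gives $\operatorname{Op}(b)u^{\varrho,L}\approx0$. Distant parts of $u^\varrho$ contribute $O(h^\infty)$, since $\|u^\varrho\|\le\varrho^{-1/2}$.

*Step 3: the angular cutoff.* Let $B:=\vartheta\operatorname{Op}(b)\vartheta$, where $\vartheta\in C_c^\infty(\Omega)$ is tame and equals $1$ within a moderate distance of the spatial support of $b$. Inside $\Omega$, $A$ is the differential operator $\sum_{i<j}(x_iD_j-x_jD_i)^2$. Hence $\|[A,B]\|\le\Lambda/h'$ with $\Lambda$ tame. Writing $f(A/\ell^2)$ as a Fourier integral of $e^{itA/\ell^2}$, we get
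$$\|[f(A/\ell^2),B]\|\le C\Lambda/(\ell^2h')\approx0.$$
Since $w^{\varrho,L}=f(A/\ell^2)u^{\varrho,L}$, the lemma follows from Step 2. ∎

We now express $\mathcal D$ in terms of fluxes. Fix a tame function $a_0(\xi)$ of compact support with $|a_0|+|\nabla a_0|\le1$. Put $\gamma(\theta):=a_0(\theta)$ and $\gamma^*(\theta):=a_0(-\theta)$, and for normalised $w$ define
$$\Phi_R(w):=\frac1R\int\varphi'(r/R)\bigl(Q^+_\gamma(r)-Q^-_{\gamma^*}(r)\bigr)\,dr .$$
This compares the flux leaving in each direction with the flux arriving in the same direction.

**Lemma 3.4.** *In the setting of Lemma 3.3, suppose that $\varepsilon:=\ell h/(L\varrho)$ is sufficiently small. Then*
$$\mathcal D_{w^{\varrho,L}}\bigl(a_0\,\varphi(r/L)\bigr)\approx\Phi_{L\varrho}(w)+O\bigl(\varepsilon+(L\varrho)^{1/2}\bigr). \tag{3.5}$$
*Suppose in addition that $\varrho=1$ and $\varepsilon\approx0$. If $\gamma_0\ge0$ is a tame smooth function on the sphere that vanishes within a moderate distance of $K$, then $\int_L^{2L}Q^-_{\gamma_0}\,dr\approx0$.*

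*Proof.* We work in the rescaled variables, with $\mu$, $Y$ and $W$ belonging to $w^{\varrho,L}$. Write $\xi_r:=\xi\cdot\theta$ and $\xi_\theta:=\xi-\xi_r\theta$. By Lemmas 3.3 and 2.4(ii), $\mu$ is concentrated on $|\xi|=1$ over the annulus $L/2\le r\le3L$. Let $\mu_0$ be its restriction to $|\xi|\le2$. On this annulus $N\le C$ and $\|W\|\le C\varepsilon^2$.

For tame $F(x)$ supported in the annulus we claim that
$$\int\langle F(h'D_r)^jY,Y\rangle\,dr\approx\int F\,\xi_r^j\,d\mu_0,\qquad j=0,1,2. \tag{3.6}$$
Radial derivatives commute with extension by zero, and $F(h'D_r)^jY$ has tame norm by (3.1). By Lemma 2.2(i), we may truncate the second factor to frequencies $|\xi|\le L_1$ at the cost of a fixed tame multiple of $L_1^{-1/2}$. The symbol calculus and (P1) then give (3.6).

Integrating by parts in $r$, we deduce that
$$\int\langle FY_\pm,Y_\pm\rangle\,dr\approx\int F\Bigl(\frac{1\pm\xi_r}2\Bigr)^2d\mu_0 . \tag{3.7}$$
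Also $(1-(h'D_r)^2)Y\approx WY$, and $1-\xi_r^2=|\xi_\theta|^2$ on the unit sphere. So (3.6) gives
$$\frac1L\int_{L\le r\le2L}|\xi_\theta|^2\,d\mu_0\approx O(\varepsilon^2). \tag{3.8}$$

On the unit sphere,
$$\xi_ra_0(\xi)=\Bigl(\frac{1+\xi_r}2\Bigr)^2\gamma(\theta)-\Bigl(\frac{1-\xi_r}2\Bigr)^2\gamma^*(\theta)+O(|\xi_\theta|).$$
By (3.7), (3.8) and the Cauchy–Schwarz inequality, the first term of $\mathcal D$, namely $L^{-1}\int\varphi'(r/L)\xi_ra_0\,d\mu$, is $\approx\Phi_{L\varrho}(w)+O(\varepsilon)$. The source term is $\approx O(L^{1/2}\varrho^{1/2})$ by Lemma 3.2(i). This proves (3.5).

If $\varepsilon\approx0$, then (3.8) shows that $\mu$ is concentrated at $\xi=\pm\theta$. The weight $(1-\xi_r)^2$ vanishes at $\xi=\theta$. For $\theta\in\operatorname{supp}\gamma_0$, let $\omega$ be the unit vector pointing to $\theta$ from its nearest point in $K$. Then $\sigma(\omega)=0$ and $\theta\cdot\omega=\operatorname{dist}(\theta,K)$. Thus $\beta$ has a moderate lower bound near $\xi=-\theta$, and $\mu$ is negligible there. The last assertion follows from (3.7) and (P1). ∎

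The next lemma says that low angular modes carry almost no flux.

**Lemma 3.5.** *Let $u$ be normalised and outgoing, let $\ell\ge1$ be tame, and let $R\le1$ be moderate. Let $w:=f(A)u$, where $|f|\le1$ and $f=0$ on $(4\ell^2,\infty)$. Then $\Phi_R(w)\approx O(R^{1/2})$.*

*Proof.* Let $\psi(t):=\varphi(|t|)$ and $v:=\psi(h^{3/2}A)u$. Then $w=f(A)v$ for small $h$. Lemma 3.4 applies to $v$ with $\varrho=1$, $L=R$ and $\varepsilon=h^{1/4}/R\approx0$.

Let $\kappa$ be small and moderate. Choose a tame function $0\le\gamma_1\le1$ on the sphere, equal to $0$ within distance $\kappa$ of $K$ and to $1$ beyond distance $2\kappa$. The analogue of (2.4) on $\Sigma$ gives $\|(1-\gamma_1)f(A)\|\le C\kappa^{1/2}\ell$, and the adjoint has the same norm. Consequently
$$\|Y_-(w)\|\le\|\gamma_1Y_-(v)\|+C\kappa^{1/2}\ell,\qquad R\le r\le2R .$$
The first term on the right is negligible in $L^2(R,2R)$, by Lemma 3.4 with $\gamma_0=\gamma_1^2$. By (P1), the average of $Q_1^-(w)$ over $(R,2R)$ is negligible. By Lemma 3.2(iii), the average of $Q_1^+(w)$ is then $\approx O(R^{1/2})$. Finally $|Q_\gamma^+|\le Q_1^+$ and $|Q^-_{\gamma^*}|\le Q_1^-$. ∎

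### 3.3. Proof of the propagation result

*Proof of Proposition 3.1.*

*Step 1: reduction to a normalised family.* After passing to a subsequence, either $\max(E,0)$ is negligible or $E$ is moderate.

In the first case (2.2) shows that $\|h\nabla u\|$ and $|E|\,\|u\|^2$ are negligible. By Lemma 2.2(i), $\mu$ is concentrated at $\xi=0$. Thus $\mathcal C(a)\approx0$ and $\mathcal D(a)\approx\operatorname{Im}\langle\alpha u,g\rangle$, where $\alpha:=a(\cdot,0)$. Testing (2.1) with $\alpha u$ bounds this last quantity by $\|\nabla\alpha\|_\infty\|u\|\,\|h\nabla u\|\approx0$.

In the second case we replace $h$ by $h/\sqrt E$, so that $E=1$. The family stays outgoing by Lemma 2.2(ii). By Lemma 2.4(ii) we may assume that $a$ is supported in $r\le1/4$, and we may then replace $u$ by $\varphi(2r)u$. Dividing by tame factors, we arrange that $u$ is normalised and that $(1+|\xi|^2)(|a|+|\nabla a|)\le1$.

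Let $\rho$ be small and moderate, and put $R:=\rho^{1/2}$. By Lemmas 2.4(ii) and 3.2(i),
$$\mathcal C(a)\approx\mathcal C(a\,\varphi(r/\rho))\approx O(\rho).$$
So $\mathcal C(a)\approx0$ by (P1). For $\mathcal D$, again by (P1), it suffices to show that
$$\mathcal D(a)\approx O\bigl(\rho^{1/4}\log(1/h)\bigr). \tag{3.9}$$

*Step 2: removal of the waves that miss the vertex.* With $\psi$ as in the proof of Lemma 3.5, put $u^\flat:=\psi(h^2A/\rho^2)u$. This family is outgoing by Lemma 3.3. By Lemma 3.2(ii), $u-u^\flat$ is negligible in $B_{\rho/4}$. By Lemma 3.2(i), the source terms in $\mathcal D$ over this ball are $\approx O(\rho^{1/2})$. Applying Lemma 2.4(ii) first to $u$ and then to $u^\flat$, we obtain
$$\mathcal D_u(a)\approx\mathcal D_u\bigl(a\,\varphi(16r/\rho)\bigr)\approx\mathcal D_{u^\flat}\bigl(a\,\varphi(r/R)\bigr)+O(\rho^{1/2}).$$

Put $a_0(\xi):=a(0,\xi)$. The symbol $(a-a_0)\varphi(r/R)$ and its $x$-gradient are bounded by $C(1+|\xi|^2)^{-1}$. So this symbol contributes $\approx O(R^{1/2})$, by Lemma 3.2(i). Now Lemma 3.4, with $\varrho=1$, $L=R$ and $\ell=\rho/h$, gives
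$$\mathcal D_u(a)\approx\Phi_R(u^\flat)+O(\rho^{1/4}). \tag{3.10}$$

*Step 3: decomposition into angular bands.* Let $\ell_j:=2^j/\rho$, and choose a standard smooth dyadic partition $\sum_{j\ge0}\psi_j^2=1$ of $[0,\infty)$. Here $\psi_0$ is supported in $[0,4\ell_0^2]$, and $\psi_j$ in $[\ell_j^2/4,4\ell_j^2]$ for $j\ge1$. Put $w_j:=\psi_j(A)u^\flat$. This vanishes unless $\ell_j\le4\rho/h$, so there are $O(\log(1/h))$ bands.

By (3.3) and the Helffer–Sjöstrand formula [21, Chapter 14], $\|[\psi_j(A),\gamma]\|\le C/\ell_j$. Hence
$$\Bigl\|\gamma-\sum_j\psi_j(A)\,\gamma\,\psi_j(A)\Bigr\|\le C\rho,$$
and likewise for $\gamma^*$. With Lemma 3.2(iii) this gives
$$\Phi_R(u^\flat)=\sum_j\Phi_R(w_j)+O(\rho).$$
By (3.10) and (P2), it remains to prove that $\Phi_R(w_j)\approx O(\rho^{1/4})$ for an arbitrary selection $j=j(h)$.

If $\ell_j$ is tame, this is Lemma 3.5. Otherwise, after passing to a subsequence, $\ell_j\ge h^{-\delta}$ for some $\delta>0$, and in particular $j\ge1$. We then magnify to the scale at which this band passes the vertex, by taking
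$$\varrho:=\ell_jh\le4\rho,\qquad h'=1/\ell_j,\qquad L:=R/(4\rho).$$
We have $w_j=f(A/\ell_j^2)u$ with $f$ as in Lemma 3.3, so $w_j^{\varrho,L}$ is outgoing. By Lemma 3.2(ii), it is negligible in $B_{1/8}$.

Split $a_0\varphi(r/L)$ into $a_0\varphi(32r)$ and a remainder. The first part contributes negligibly to $\mathcal D$, because the family is negligible on its support. The remainder is supported away from the vertex, so Lemma 2.4(ii) applies to it. Therefore the left side of (3.5) is negligible. Since $L\varrho\le R$,
$$\Phi_{L\varrho}(w_j)\approx O(1/L+R^{1/2}).$$
By Lemma 3.2(iii), $\Phi_R(w_j)$ differs from $\Phi_{L\varrho}(w_j)$ by $O(1/L+R^{1/2})=O(\rho^{1/4})$. This proves (3.9). ∎

Lemmas 2.4 and 2.5 and Proposition 3.1 complete the induction, and so prove Theorem 2.3.

## 4. The resolvent and the wave equation

We return to the setting of §1.4.

### 4.1. The resonance-free region

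**Theorem 4.1.** *Let $K\subset\mathbb R^n$ be a compact convex polyhedron with nonempty interior, each facet being sound-soft or sound-hard, and let $\chi\in C_c^\infty(\mathbb R^n)$. There exist $\delta,k_0,C,M>0$ such that $\chi R(k)\chi$ is holomorphic in the region (1.1) and satisfies (1.2) there.*

We may assume that $0\le\chi\le1$ and that $\chi=1$ near $K$. The theorem will follow from the next proposition and the maximum principle.

**Proposition 4.2.** *There exist $\delta,k_0>0$ such that $\chi R(k)\chi$ is holomorphic, with norm at most $1$, for $\operatorname{Re}k\ge k_0$ and $-\delta\log\operatorname{Re}k\le\operatorname{Im}k\le1$.*

*Proof.* A bounded meromorphic function has no poles, so it suffices to prove the bound away from the poles. If it fails for every $\delta$ and $k_0$, there is a sequence $k=h^{-1}+i\kappa$, with $h\to0$ and $|\kappa|=o(\log(1/h))$, and there are $f$ and $u=R(k)f$ with
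$$\operatorname{supp}f\subset\operatorname{supp}\chi,\qquad\|f\|\le1,\qquad\|\chi u\|=1 .$$
Note that $e^{C|\kappa|}$ is tame for every $C$.

*Step 1: $u$ is locally tame and outgoing.* We use the classical bound $C|k|^{-1}e^{C|\kappa|}$ for the free resolvent $R_0(k)$ between $L^2$ spaces of bounded sets. For odd $n$ this is [8, Theorem 3.1]. For even $n$ it follows in the same way from
$$R_0(k)=\int_0^\infty e^{ikt}\,\frac{\sin(t\sqrt{-\Delta})}{\sqrt{-\Delta}}\,dt,$$
after rotating the contour in the tail, where the kernel is a multiple of $(t^2-|x-y|^2)^{-(n-1)/2}$.

For any $\vartheta\in C_c^\infty(\mathbb R^n)$ equal to $1$ near $K$,
$$(1-\vartheta)u=R_0(k)\bigl((1-\vartheta)f+[\Delta,\vartheta]u\bigr). \tag{4.1}$$
This is clear for $\operatorname{Im}k>0$ and extends by analytic continuation. Take a fixed $\vartheta$ supported in the interior of $\{\chi=1\}$. Interior estimates give $\|[\Delta,\vartheta]u\|\le C/h$, so $u$ has tame norm on every fixed ball. On such a ball,
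$$(h^2H-1)u=hg,\qquad g=2i\kappa u+hf-h\kappa^2u\approx2i\kappa u. \tag{4.2}$$

Now let $b$ be supported in a set (2.3), and take in (4.1) a tame $\vartheta$ supported within $1/(2L)$ of $K$. The contribution of $f$ is negligible. For $x$ within $1/(4L)$ of the spatial support of $b$, and $y\in\operatorname{supp}\vartheta$, the kernel of $R_0(k)$ is $e^{i|x-y|/h}$ times an amplitude each of whose derivatives is $O(h^{-n})$. Moreover $(x-y)\cdot\omega>0$, whereas $\xi\cdot\omega\le-1/L$ on $\operatorname{supp}b$. Integration by parts in the direction $\omega$ shows that $[\Delta,\vartheta]u$ contributes $O(h^\infty)$.

By Lemma 2.2(ii), $u$ is therefore outgoing once it is cut off outside a fixed ball, which we may take as large as we wish.

*Step 2: $u$ is negligible on $\operatorname{supp}\chi$.* Let $\operatorname{supp}\chi\subset B_d$. Put $c(x,\xi):=\chi(x)^2c_1(\xi)$, where $c_1$ is smooth, supported in $1/2\le|\xi|\le2$, and equal to $1$ near $|\xi|=1$. Define the tame symbol
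$$a(x,\xi):=\int_0^\infty\varphi(t/6d)\,e^{-2\kappa t}\,c(x+t\xi,\xi)\,dt .$$
It is supported over a fixed ball, and it satisfies
$$\xi\cdot\nabla_xa-2\kappa a=-c-c_2,\qquad c_2:=\frac1{6d}\int_0^\infty\varphi'(t/6d)\,e^{-2\kappa t}\,c(x+t\xi,\xi)\,dt .$$
Theorem 2.3 and (4.2) give $\int(c+c_2)\,d\mu\approx0$.

On $\operatorname{supp}c_2$ take $\omega:=-\xi/|\xi|$. Then $x\cdot\omega\ge2d\ge\sigma(\omega)+d$ and $\xi\cdot\omega\le-1/2$. So $\beta$ is bounded below there, and $\int c_2\,d\mu\approx0$. Since $\mu$ is concentrated on $|\xi|=1$, we conclude that
$$1=\|\chi u\|^2\approx\int c\,d\mu\approx0,$$
which is a contradiction. ∎

*Proof of Theorem 4.1.* For $\operatorname{Im}k\ge1$ the spectral theorem gives $\|R(k)\|\le1/|k|$.

Let $\delta$ be as in Proposition 4.2. For large $k_1>0$ put $y:=\delta\log(k_1/2)$ and $M:=1+1/\delta$. On the rectangle $|\operatorname{Re}k-k_1|\le k_1/2$, $-y\le\operatorname{Im}k\le1$, consider
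$$F(k):=\exp\bigl(-(k-k_1)^2/y-iMk\bigr)\,\chi R(k)\chi .$$
On the top side, $\|F\|\le C/k_1$. On the bottom side, $\|F\|\le e^{y-My}=2/k_1$. On the vertical sides, $\|F\|\le\exp(-k_1^2/(4y)+y+M)\le C/k_1$.

By the maximum principle, $\|F\|\le C/k_1$ throughout the rectangle. Taking $\operatorname{Re}k=k_1$, and then halving $\delta$, gives (1.2) in the region (1.1). ∎

### 4.2. The weak Huygens principle

**Theorem 4.3.** *In the setting of Theorem 4.1 there exists $T>0$ such that, for every integer $N\ge0$ and all $|t|\ge T(N+1)$, the operator $\chi H^{N/2}e^{-it\sqrt H}\chi$ extends to a bounded operator on $L^2(\Omega)$.*

*Proof.* We may take $\chi$ real and, by passing to adjoints, $t>0$. For $\psi\in C_c^\infty(1/2,2)$ and small $h$, Stone's formula gives
$$\chi H^{N/2}e^{-it\sqrt H}\psi(h\sqrt H)\chi=\frac1{\pi i}\int_0^\infty k^{N+1}e^{-itk}\psi(hk)\,\chi\bigl(R(k)-R(-k)\bigr)\chi\,dk .$$
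Replace $\psi$ by an almost analytic extension, and shift the contour to $\operatorname{Im}k=-\frac\delta2\log(1/h)$. Theorem 4.1 applies to both terms, since $R(-k)=R(\bar k)^*$.

For $t\ge M$ the area integral is $O(h^\infty)$, because $|\operatorname{Im}(hk)|\le Ch\log(1/h)$ between the contours. The new contour contributes $O(h^{-N-1+\delta(t-M)/2})$. This is $O(h)$ when $t\ge M+2(N+2)/\delta$. We sum over a dyadic partition of unity, and note that the low-frequency part is bounded. ∎

For large $t$ it follows that, if $u$ solves the wave equation with data supported in a fixed ball, then $u(t)$, $Hu(t)$, $\partial_tu(t)$ and $H\partial_tu(t)$ are bounded locally in $L^2$ by the norm of the data. Bounded subsets of $D(H)$ with support in a fixed ball are precompact in $H^1(\Omega)$. The localised solution operator is therefore compact on the energy space, as Lax and Phillips predicted.

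## 5. Conclusion

We have shown that every convex polyhedron has a logarithmic resonance-free region, and that waves outside it gain regularity at a rate linear in time. This holds in every dimension and for any assignment of Dirichlet and Neumann conditions to the facets. The mechanism is Theorem 2.3: a wave that is outgoing in each of the overlapping half-spaces cannot, to leading order, be turned by an edge or a vertex.

Our argument gives no explicit value for $\delta$ in (1.1). The results for isolated cone points [9, 10] suggest that strings of resonances lie along logarithmic curves determined by the diffractive orbits on $\partial K$, so that the shape of (1.1) should be optimal. We have not proved this.

Convexity enters through the covering by half-spaces and through the inclusion of $K$ in its tangent cones. For nonconvex polyhedra a diffracted wave can strike the obstacle again, and a logarithmic region would require a version of Theorem 2.3 that allows reflection. Curved facets and edges pose a separate problem, because the exact symmetries used in Lemma 2.5 and §3.1 are then lost.

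## References

1. D. Baskin and J. Wunsch, *Resolvent estimates and local decay of waves on conic manifolds*, J. Differential Geom. 95 (2013); arXiv:1209.4883.
2. A.-S. Bonnet-Ben Dhia, S. N. Chandler-Wilde and S. Fliss, *On the half-space matching method for real wavenumber*, SIAM J. Appl. Math. 82 (2022); arXiv:2111.06793.
3. A.-S. Bonnet-Ben Dhia, S. Fliss and A. Tonnoir, *The halfspace matching method: a new method to solve scattering problems in infinite media*, J. Comput. Appl. Math. 338 (2018).
4. N. Burq, *Semi-classical estimates for the resolvent in nontrapping geometries*, Int. Math. Res. Not. (2002).
5. S. N. Chandler-Wilde and P. Monk, *Wave-number-explicit bounds in time-harmonic scattering*, SIAM J. Math. Anal. 39 (2008).
6. S. N. Chandler-Wilde and B. Zhang, *A uniqueness result for scattering by infinite rough surfaces*, SIAM J. Appl. Math. 58 (1998).
7. J. Cheeger and M. Taylor, *On the diffraction of waves by conical singularities I, II*, Comm. Pure Appl. Math. 35 (1982).
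8. S. Dyatlov and M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.
9. J. Galkowski, *A quantitative Vainberg method for black box scattering*, Comm. Math. Phys. 349 (2017).
10. L. Hillairet and J. Wunsch, *On resonances generated by conic diffraction*, Ann. Inst. Fourier 70 (2020).
11. P. D. Lax and R. S. Phillips, *Scattering Theory*, Academic Press, 1967.
12. R. B. Melrose, *Singularities and energy decay in acoustical scattering*, Duke Math. J. 46 (1979).
13. R. B. Melrose and J. Sjöstrand, *Singularities of boundary value problems I, II*, Comm. Pure Appl. Math. 31 (1978) and 35 (1982).
14. R. Melrose, A. Vasy and J. Wunsch, *Diffraction of singularities for the wave equation on manifolds with corners*, Astérisque 351 (2013); arXiv:0903.3208.
15. R. Melrose and J. Wunsch, *Propagation of singularities for the wave equation on conic manifolds*, Invent. Math. 156 (2004).
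16. C. S. Morawetz, *The decay of solutions of the exterior initial-boundary value problem for the wave equation*, Comm. Pure Appl. Math. 14 (1961).
17. J. Sjöstrand and M. Zworski, *Complex scaling and the distribution of scattering poles*, J. Amer. Math. Soc. 4 (1991).
18. S.-H. Tang and M. Zworski, *From quasimodes to resonances*, Math. Res. Lett. 5 (1998).
19. B. R. Vainberg, *On the short wave asymptotic behaviour of solutions of stationary problems and the asymptotic behaviour as $t\to\infty$ of solutions of non-stationary problems*, Russian Math. Surveys 30 (1975).
20. A. Vasy, *Propagation of singularities for the wave equation on manifolds with corners*, Ann. of Math. 168 (2008).
21. M. Zworski, *Semiclassical Analysis*, AMS, 2012.
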